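\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\e{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\PMod}{{\rm PMod}}

\begin{document}

\title[Finite presentation of hyperelliptic Torelli groups]
{Point pushing, transvections, and the finite presentation of hyperelliptic Torelli groups}
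\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hyperelliptic Torelli group $\SI_g$ consists of the mapping classes of a closed surface of genus $g$ that commute with a hyperelliptic involution and act trivially on homology. We prove that $\SI_g$ is finitely presented for all $g\ge 4$. This bound on the genus is sharp. We also show that for $n\ge4$ the kernel of the Burau representation of the braid group $B_n$ at $t=-1$ is finitely presented if and only if $n\ge 9$. The proof uses a general criterion for the finite presentability of the kernel of a map onto an arithmetic symplectic group, which can be checked one transvection at a time.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{BH} Birman and Hilden showed that the centraliser of a hyperelliptic involution in the mapping class group of genus $g\ge2$ is a central extension, by $\Z/2$, of the mapping class group of a sphere with $2g+2$ marked points. The kernel of the action of this centraliser on first homology is the \emph{hyperelliptic Torelli group} $\SI_g$. It is the fundamental group of each component of the branch locus of the period map. It is closely related to the kernel $\BI_n$ of the unreduced Burau representation of $B_n$ at $t=-1$: Brendle and Margalit \cite{BM} proved that $\BI_{2g+1}\cong\SI_g\times\Z$.

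McCullough and Miller \cite{MM} showed that $\SI_2$ is not finitely generated. Brendle, Childers and Margalit \cite{BCM} proved that $H_{g-1}(\SI_g,\Z)$ is infinitely generated for all $g\ge2$, so $\SI_3$ is not finitely presented; its second homology has recently been studied by Spiridonov \cite{Spi}. Brendle, Margalit and Putman \cite{BMP} found an infinite generating set for $\SI_g$ consisting of Dehn twists. Whether $\SI_g$ is finitely presented in higher genus is left open in \cite{BCM}, and is asked by Margalit and Winarski \cite[Question 11.6]{MW}. We answer this question in every genus.

\begin{thmA}\label{A}
Let $g\ge 2$. The group $\SI_g$ is finitely presented if and only if $g\ge4$.
\end{thmA}

\begin{corA}\label{B}
Let $n\ge4$. The group $\BI_n$ is finitely presented if and only if $n\ge9$.
\end{corA}

Our starting point is an idea from the work of Bridson and Kochloukova on weak commutativity \cite[Proposition 4.1]{BK}. To control an outer automorphism of a normal subgroup, they break the homology of the subgroup into pieces and use on each piece a different representative of the automorphism, one that visibly does nothing there. Gaifullin \cite{Gai} used an argument of this kind to show that transvections act unipotently on the homology of the full Torelli group in degrees at most $g-2$. Using bounded generation of $\Sp_{2g}(\Z)$, he deduced that these homology groups are finitely generated. We shall apply the idea to relations in place of homology classes. The following conditions replace unipotence.

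Let $N$ be a normal subgroup of $G$. An element $t\in G$ is \emph{$1$-tame} if, for each $y\in N$, the set $\{t^nyt^{-n}\mid n\in\Z\}$ lies in a finitely generated subgroup of $N$. If $N$ is finitely generated, we say that $t$ is \emph{$2$-tame} if the following holds: whenever $N=F/R$ with $F$ free of finite rank, and $f\in{\rm Aut}(F)$ induces conjugation by $t$, each orbit $\{f^n(r)\mid n\in\Z\}$ with $r\in R$ lies in the normal closure of a finite subset of $R$.

\begin{thmA}\label{C}
Let $1\to N\to G\to Q\to1$ be exact, where $Q$ has finite index in $\Sp_{2g}(\Z)$ and $g\ge3$.
\begin{enumerate}
\item If $G$ is finitely generated and every transvection has a positive power with a $1$-tame lift to $G$, then $N$ is finitely generated.
\item If $G$ is finitely presented, $N$ is finitely generated, and every transvection has a positive power with a $2$-tame lift to $G$, then $N$ is finitely presented.
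\end{enumerate}
\end{thmA}

Bounded generation does not by itself give Theorem \ref{C}, because $Q$ does not act on the relations of $N$. We show that the discrepancy is central in a suitable sense, by adapting the Dennis--Vaserstein decomposition from the stability theory of $K_2$ (cf.\ \cite{Stein}).

To verify tameness for $N=\SI_g$ we need a structural result about stabilisers. Let $\alpha$ be an arc joining two marked points of the sphere and let $N_\alpha<N$ be its stabiliser. Forgetting the endpoints of $\alpha$ gives the Birman exact sequence of \cite{BM},
$$1\to K_\alpha\to N_\alpha\to\SI_{g-1}\to1,$$
where $K_\alpha$ is free of infinite rank.

\begin{thmA}\label{D}
\begin{enumerate}
\item If $g\ge3$, then $K_\alpha$ lies in a finitely generated subgroup of $N_\alpha$. If $g\ge4$ and $\beta$ is an arc disjoint from $\alpha$, then $K_\alpha\cap N_\beta$ lies in a finitely generated subgroup of $N_\alpha\cap N_\beta$.
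\item If $g\ge4$, there is a finitely presented group $P_0$ mapping onto $\SI_{g-1}$ such that the fibre product $N_\alpha\times_{\SI_{g-1}}P$ is finitely presented for every finitely presented intermediate quotient $P_0\twoheadrightarrow P\twoheadrightarrow\SI_{g-1}$.
\end{enumerate}
\end{thmA}

The proof of Theorem \ref{D} combines $\Sigma$-invariants with symplectic symmetry, as Ershov and He \cite{EH} and Church, Ershov and Putman \cite{CEP} did for the Johnson filtration.

Section 1 contains background material. Theorem \ref{C} is proved in Section 2 and Theorem \ref{D} in Section 3. In Section 4 we lift certain infinitely generated subgroups of $\SI_g$ to finitely presented covers, in a canonical way. In Section 5 we glue these lifts together to prove Theorem \ref{A} and Corollary \ref{B}. Theorem \ref{D}(2) and Section 4 use the finite generation of $\SI_g$ for $g\ge3$. This is Proposition \ref{fg}, whose proof depends on neither of them.

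\section{Preliminaries}

We use \cite{FM} for standard facts about mapping class groups, and \cite{Quillen} for the topology of posets.

\subsection{Symplectic groups}
We write $T_v(u)=u+\<u,v\>v$ for a transvection, and $E_{v,w}=T_{v+w}T_v^{-1}T_w^{-1}$ when $\<v,w\>=0$. Fix a symplectic basis $e_1,f_1,\dots,e_g,f_g$, where $e_i$ has weight $\e_i$. The root elements $x_\lambda(a)$ are the powers of $T_v$ (for the long roots $\pm2\e_i$) and of $E_{v,w}$ (for the short roots $\pm\e_i\pm\e_j$), with $v,w$ distinct basis vectors. They satisfy the Chevalley commutator formula.

Subgroups of finite index in $\Sp_{2g}(\Z)$ are finitely presented and of type ${\rm FP}_\infty$ \cite{BS}. Tavgen \cite{Tav} proved that for $g\ge2$ there is an integer $l$ such that each element of $\Sp_{2g}(\Z)$ is a product of $l$ root elements. Let $Q(m)$ be the subgroup generated by all the $x_\lambda(m)$.

\begin{lemma}\label{bg}
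If $g\ge3$ and $m\ge1$, then $Q(m)$ has finite index in $\Sp_{2g}(\Z)$, and it is a product of finitely many cyclic groups of the form $\<x_\lambda(m)\>$.
\end{lemma}

\begin{proof}
An element of $x_\lambda(2m^2\Z)$ is a commutator of two root elements of level $m$ whose roots differ from $\pm\lambda$. By the commutator formula, its conjugate by any root element is therefore a product of at most $12$ root elements of level $m$. Put $m_0=m$ and $m_{i+1}=2m_i^2$. Given $q=\prod_{i=1}^lx_{\lambda_i}(n_i)$, write $n_i=m_lk_i+r_i$ with $0\le r_i<m_l$, and move the factors $x_{\lambda_i}(r_i)$ to the right. This expresses $q$ as a product of boundedly many root elements of level $m$ and one element of a fixed finite set. If $q\in Q(m)$, that last element also lies in $Q(m)$. Both assertions follow.
\end{proof}

\subsection{$\Sigma$-invariants}\label{sigma}
Let $Y$ be the Cayley graph of a finitely generated group $A$ (the case $k=1$), or the Cayley $2$-complex of a finite presentation of $A$ (the case $k=2$). Given a non-zero character $\chi:A\to\R$, the \emph{height} of a compact subset of $Y$ is the least value of $\chi$ on the vertices of the smallest subcomplex containing it. One has $\chi\in\Sigma^k(A)$ if and only if some equivariant cellular map $Y\to Y$ strictly raises the height of every cell. This condition is independent of $Y$ and open in $\chi$.

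If $[A,A]\le B\le A$, and $\Sigma^k(A)$ contains every non-zero character that vanishes on $B$, then $B$ is finitely generated (for $k=1$) or finitely presented (for $k=2$). These facts are due to Bieri, Neumann and Strebel \cite{BNS} and Renz \cite{Renz}; see also \cite{BR}.

\subsection{Disc systems}
Let $S$ be a sphere with $2g+2\ge4$ marked points, let $\tilde S$ be the double cover branched over them, and let $H=H(S)=H_1(\tilde S,\Z)$. The lifts of pure mapping classes form a finitely presented group $G=G(S)$, which is an extension of $\PMod(S)$ by the deck involution $\iota$. By results of Arnol'd and A'Campo, the image of $\rho:G\to\Sp(H)$ is the level $2$ subgroup; see \cite{AC} and \cite[Section 2]{BMP}. The kernel $N=N(S)$ embeds in $\PMod(S)$. It is trivial if $g=1$, and it is $\SI_g$ if $g\ge2$.

A loop in the complement of the marked points is \emph{even} if it lifts to closed loops in $\tilde S$. An even loop is \emph{null} if its lifts are null-homologous. The lifts of an even simple closed curve have classes $\pm y$, and the twist about the curve lifts to an element of $G$ that acts as $T_y^2$.

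A \emph{disc system} $\D$ is an isotopy class of families of at least two disjoint discs in $S$ that partition the marked points into non-empty sets. A disc is \emph{odd} or \emph{even} according to the number of marked points in it. A disc with one marked point is \emph{trivial} and is omitted from the notation. An \emph{arc} always joins two distinct marked points, and we identify it with a disc neighbourhood, so a set of disjoint arcs is a disc system. The preimage of an arc $\alpha$ is a non-separating curve, with class $\pm[\alpha]$.

Let $G_\D<G$ consist of the classes represented by maps that are the identity above the non-trivial discs of $\D$, and put $N_\D=N\cap G_\D$. Let $V_\D<H$ be spanned by the homology of the preimages of these discs.

\begin{lemma}\label{image}
The group $\rho(G_\D)$ has finite index in the pointwise stabiliser of $V_\D$ in $\Sp(H)$. The index is bounded in terms of $g$.
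\end{lemma}

\begin{proof}
We work rationally. The radical $I$ of $V_\D$ is spanned by the classes $a_i$ of the boundaries of the even discs. We have $V_\D^\perp=I\oplus U$, where $U$ is the homology of the double cover of a disc that surrounds all but one of the odd discs and no even disc, each odd disc being treated as one branch point. (If there are no odd discs, $U=0$.) The pointwise stabiliser is an extension of $\Sp(U)$ by a unipotent group with graded pieces $I\otimes U$ and ${\rm Sym}^2I$.

By A'Campo's theorem, braiding the odd discs gives a subgroup of finite index in the integral points of $\Sp(U)$. Twists about curves surrounding one or two even discs give $T_{a_i}^2$ and $T_{a_i\pm a_j}^2$, which span ${\rm Sym}^2I$. Twists about curves surrounding two odd discs, with and without an even disc, give $T_{d\pm a_i}^2T_d^{-2}$ for a set of classes $d$ spanning $U$, and these span $I\otimes U$. So the index is finite. It is bounded because there are finitely many topological types of $\D$.
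\end{proof}

\subsection{Forgetting arcs}
Let $g\ge2$, let $\alpha$ be an arc, and put $a=[\alpha]$. The group $G_\alpha$ is a pure braid group on $2g$ strands, and the generator $z$ of its centre acts as $T_a^2$. Let $S/\alpha$ denote $S$ with the endpoints of $\alpha$ unmarked. Its double cover is obtained by cutting $\tilde S$ along the preimage of $\alpha$ and adding two caps. Thus $H(S/\alpha)=a^\perp/\Z a$, and there is a homomorphism $p_\alpha:G_\alpha\to G(S/\alpha)$ covering the forgetful map. Its restriction $N_\alpha\to N(S/\alpha)$ has kernel $K_\alpha$. We define $S/\tau$ and $p_\tau$ similarly for a set $\tau$ of disjoint arcs.

Suppose that $\alpha\in\D$. By the Birman exact sequence, the kernel of $p_\alpha$ on $G_\D$ consists, up to powers of $z$, of the pushes of $\alpha$ around even loops $u$ that avoid the other discs. The push determines the homotopy class of $u$ in the punctured sphere $S/\alpha$. It drags the two caps along the lifts $\tilde u$ and $\iota\tilde u$, so it acts on $a^\perp$ by
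\begin{equation}\label{push}
y\mapsto y\pm2\<y,[\tilde u]\>a.
\end{equation}
An element of level $2$ that fixes $a^\perp$ pointwise is a power of $T_a^2$. So each loop $u$ that is null for $S/\alpha$ has a unique push ${\rm Push}(u)$ lying in $N$, and $K_\alpha\cap N_\D$ consists of these pushes (cf.\ \cite{BM}).

\begin{lemma}\label{section}
Let $g\ge3$, and let $\sigma$ be $\{\alpha\}$ or a pair of disjoint arcs $\{\alpha,\beta\}$. Then $p_\alpha:N_\sigma\to N(S/\alpha)_{\sigma\smallsetminus\alpha}$ has a homomorphic section $j_\alpha$. In the second case it can be chosen so that $p_\beta j_\alpha p_\alpha$ factors through $p_\beta$.
\end{lemma}

\begin{proof}
Choose marked points $q,q_0,q_1$ not on $\sigma$. Choose a disc $\Delta$ that misses $\alpha$ and $q$, and contains the other marked points and the other arc. Identify $\PMod(S/\alpha)$ with the group of pure braids in $\Delta$ in which $q_0$ and $q_1$ have linking number zero. This gives a section of the forgetful map that commutes with forgetting the endpoints of $\beta$.

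An element of $N(S/\alpha)$ gives a braid that acts as $\pm1$ on the homology above $\Delta$. A braid acting as $+1$ is a product of squares of twists \cite[Theorem C]{BMP}, so its linking numbers are even. The full twist acts as $-1$, so a braid acting as $-1$ has odd linking numbers. Hence our braid acts as $+1$, and lies in $N$.
\end{proof}

\begin{lemma}\label{gen}
Let $g\ge3$. Let $\D$ consist of a set $\sigma$ of at most $g$ arcs and at most one disc $E$ with three marked points. Put $J_\alpha=K_\alpha\cap N_\D$ for $\alpha\in\sigma$, and let $\tau\subseteq\sigma$ with $|\tau|\le g-1$.
\begin{enumerate}
\item The kernel of $p_\tau$ on $N_\D$ is $J_\tau:=\prod_{\alpha\in\tau}J_\alpha$. If $|\tau|=g-1$, then $J_\tau=N_\D$. If $|\tau|=g-2$ and $E$ is present, then $N_\D/J_\tau$ is cyclic.
\item Suppose that $\D=\sigma$ and $\gamma\in\sigma\smallsetminus\tau$. If $|\tau|\le g-2$, then $J_\gamma\cap J_\tau$ is generated by the groups $J_\gamma\cap J_\alpha$ with $\alpha\in\tau$. If $|\tau|=g-1$, it is generated by these groups and one further element.
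\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\gamma\in\sigma\smallsetminus\tau$. Let $q$ be $E$ if it is present, and a marked point not on $\sigma$ otherwise. Let $\Phi$ be the fundamental group, based at $\gamma$, of the complement of all the other discs. It has a geometric basis of loops around the discs other than $q$. Let $r_\tau$ be the retraction of $\Phi$ that kills the basis elements corresponding to $\tau$.

The image of $r_\tau$ is carried by a disc that misses $\tau$ and contains an odd number of marked points of $S/\gamma$. The homology above this disc injects into both $H(S/\gamma)$ and $H(S/(\tau\cup\gamma))$. So a loop in the image of $r_\tau$ is null for one of these spheres if and only if it is null for the other. It follows that $r_\tau$ preserves null loops. It also follows, for $|\tau|\le g-2$, that $p_\tau$ maps $J_\gamma$ onto the kernel of $p_\gamma$ on $N(S/\tau)_{\D\smallsetminus\tau}$.

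The first assertion of (1) now follows by induction on $|\tau|$. The other two hold because $N$ is trivial in genus $1$, and because a pure $3$-braid that acts as $\pm1$ on homology is central.

For (2), let $u$ be a null loop. Applying the retractions $r_\alpha$ one at a time, we write $u=(\prod_{\alpha\in\tau}u_\alpha)\,r_\tau(u)$, with $u_\alpha$ null and $r_\alpha(u_\alpha)=1$. Then ${\rm Push}(u_\alpha)\in J_\gamma\cap J_\alpha$. If $|\tau|\le g-2$ and $p_\tau({\rm Push}(u))=1$, then $r_\tau(u)=1$, since a push in $S/\tau$ determines its loop. If $|\tau|=g-1$, then $r_\tau(\Phi)$ is cyclic.
\end{proof}

\section{Proof of Theorem \ref{C}}

Both parts will follow from one statement. Let $\Gamma$ be a finitely generated group mapping onto $Q$, with kernel $\Theta$. Suppose that $\Theta$ is the union of a directed family of subgroups, and that conjugation by $\Gamma$ preserves this family. A subset of $\Theta$ is \emph{small} if it lies in a member of the family. An element $t\in\Gamma$ is \emph{tame} if $\bigcup_{n\in\Z}t^nMt^{-n}$ is small for every small $M$.

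\subsection{A centrality result}

\begin{lemma}\label{nilp}
Let $t_1,\dots,t_r$ be tame, with images $q_i\in Q$. Suppose that $[q_i,q_j]\in\<q_{j+1},\dots,q_r\>$ for $i<j$, and that no non-zero power of $q_i$ lies in $\<q_{i+1},\dots,q_r\>$. Then $\<t_1,\dots,t_r\>\cap\Theta$ is small.
\end{lemma}

\begin{proof}
For a small subgroup $M$ put $H_j(M)=\<M,t_j,\dots,t_r\>$. We claim that for $i<j$ all the groups $t_i^nH_j(M)t_i^{-n}$ lie in a single $H_j(M')$. For $j=r+1$ this is tameness. In general, after enlarging $M$, we have $t_it_jt_i^{-1}=t_jy$ with $y\in H_{j+1}(M)$. Hence $t_i^nt_jt_i^{-n}\in t_j\<t_i^kyt_i^{-k}\mid k\in\Z\>$, and the claim follows by descending induction on $j$.

So each element of $H_i(M)$ has the form $ht_i^n$ with $h\in H_{i+1}(M')$. If it lies in $\Theta$, then $n=0$. Apply this for $i=1,\dots,r$ in turn.
\end{proof}

\begin{proposition}\label{central}
Suppose that every transvection has a positive power with a tame lift. Then there are a generating set $C$ of $\Theta$ and a subgroup $\Gamma_1\ge\Theta$ of finite index in $\Gamma$ such that $\{c^{-1}scs^{-1}\mid c\in C\}$ is small for each $s\in\Gamma_1$.
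\end{proposition}

\begin{proof}
Let $t_1,t_2,t_3$ be tame lifts of $T_{v+w}^m,T_v^{-m},T_w^{-m}$, where $v,w$ are distinct orthogonal basis vectors. By Lemma \ref{nilp}, there is a small $M$ with $(t_1t_2t_3)^n\in Mt_1^nt_2^nt_3^n$ for all $n$, so $t_1t_2t_3$ is tame. We can therefore fix $m$ such that every $x_\lambda(m)$ has a tame lift $t_\lambda$.

Let $A$ be the ring $\Z^\N$. Let $\Theta^b<\Gamma^\N$ be the group of sequences whose set of terms is small, and let $W$ be the quotient by $\Theta^b$ of its normaliser in $\Gamma^\N$. There is a natural map $W\to\Sp_{2g}(A)$, and the constant sequences give a copy of $Q$ in $W$. By tameness, for each $\nu\in A$ the sequence $(t_\lambda^{\nu_i})_i$ defines an element $X_\lambda(m\nu)\in W$ lying over $x_\lambda(m\nu)$.

Apply Lemma \ref{nilp} to the roots in an open half-space, ordered by height. It shows that the subgroup generated by the corresponding groups $X_\lambda(mA)$ injects into $\Sp_{2g}(A)$. In particular, the $X_\lambda$ satisfy the Chevalley commutator formula.

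Put $m'=2m^3$. Let $E<W$ be generated by all the $X_\lambda(m'A)$, and let $Z$ be the kernel of $E\to\Sp_{2g}(A)$. We claim that $Z$ commutes with $X_{2\e_1}(m)$. Consider the subgroups generated by the $X_\lambda(mA)$ for the following sets of roots:
$$U^\pm:\ \pm(\e_i+\e_j)\ \ (i\le j),\qquad B^\pm:\ \pm(\e_i-\e_g)\ \ (i<g),\qquad C^\pm:\ \pm2\e_g.$$
Define $V^\pm$ in the same way, using the roots of $U^\pm$ and $B^\pm$ other than $\pm2\e_g$. Then $U^\pm B^\pm=V^\pm C^\pm$, and each of $C^+,C^-$ normalises each of $V^+,V^-$.

The group $W$ acts on $A^{2g}\times W$, by conjugation on the second factor. Let $\mathcal L$ be the set of pairs $(v,\tilde T_v)$, where $v=\sum v_ie_i$ is unimodular, $v\equiv e_1\pmod m$, and $\tilde T_v\in U^+$ is the lift of $T_v^m$. Let $\mathcal L_0$ be the subset where $v_g=0$. The groups $X_{\e_i-\e_j}(mA)$ preserve $\mathcal L$ and normalise $U^\pm$, while $C^\pm$ fixes $\mathcal L_0$ pointwise.

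We have $\mathcal L=B^+B^-\mathcal L_0$. Indeed, $(v_1,\dots,v_{g-1},mv_g)$ is unimodular, $g-1\ge2$, and $\Z$ has stable rank $2$. So an element of $B^+$ makes $(v_1,\dots,v_{g-1})$ unimodular, and an element of $B^-$ then clears $v_g$. Therefore
$$\Omega:=U^+U^-\mathcal L=U^+B^+U^-B^-\mathcal L_0=V^+C^+V^-C^-\mathcal L_0=V^+V^-\mathcal L_0.$$
The first expression shows that $\Omega$ is invariant under $U^+$ and the $X_{\e_i-\e_j}(mA)$. The last shows that it is invariant under $C^-$. The commutators of $X_{-2\e_g}(a)$ with $X_{\e_g-\e_i}(\pm m)$, for $a\in mA$, generate a group containing $X_{-2\e_i}(2m^3A)$ and $X_{-\e_g-\e_i}(2m^2A)$. One more commutator gives $X_{-\e_i-\e_j}(2m^3A)$. So $\Omega$ is invariant under $E$.

Suppose that $u^+u^-(v,\tilde T_v)\in\Omega$ has first coordinate $e_1$. As $u^+$ fixes $e_1$, we get $u^-v=e_1$. This forces $v=e_1$, and $u^-$ involves only roots $-\e_i-\e_j$ with $i,j\ge2$. So both $u^+$ and $u^-$ commute with $\tilde T_{e_1}$. Thus $\Omega$ has just one element with first coordinate $e_1$, and $Z$ must fix it. This proves the claim.

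By symmetry, the centraliser $Q_1$ of $Z$ in $Q$ contains $x_\lambda(m)$ for all long roots $\lambda$. It is normalised by $Q(m')$, so by the commutator formula it contains $Q(mm')$. By Lemma \ref{bg} it has finite index. Let $\Gamma_1$ be its preimage.

The preimage of $Q(m')$ in $\Gamma$ is generated by the elements $t_\lambda^{m'/m}$ and a finite subset of $\Theta$. By Lemma \ref{bg}, it has a transversal to $\Theta$ inside a fixed finite product of the cyclic groups $\<t_\lambda^{m'/m}\>$. Let $C$ be the resulting set of Schreier generators of $\Theta$. A sequence enumerating $C$ defines an element of $Z$. This element commutes in $W$ with each $s\in\Gamma_1$, which is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{C}(1)}
Apply Proposition \ref{central} to $\Gamma=G$ and the family of finitely generated subgroups of $N$. Let $S_1$ be a finite symmetric generating set of $\Gamma_1$. As $\Gamma_1/N$ is finitely presented, $N$ is the normal closure in $\Gamma_1$ of a finite set $B$. Choose a finite $C_0\subseteq C$ such that $\<C_0\>$ contains $B$ and all the elements $c^{-1}scs^{-1}$ with $c\in C$ and $s\in S_1$. Then $\<C_0\>$ is normal in $\Gamma_1$, so it equals $N$. \qed

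\subsection{Proof of Theorem \ref{C}(2)}
Write $N=F/R$ with $F$ free of finite rank. After doubling the rank by adding generators that map to $1$, every automorphism of $N$ lifts to $F$, by Nielsen transformations. So there is a free group $\Gamma$ of finite rank that maps onto $G$ and acts compatibly on $F$. Let $\Theta=\ker(\Gamma\to Q)$.

We first show that $R$ is the normal closure in $F\rtimes\Gamma$ of a finite set $B$; compare the 1-2-3 Theorem of \cite{BBMS}. The kernel $L$ of $F\rtimes\Gamma\to G$ is finitely normally generated in $F\rtimes\Gamma$, and hence so is $R'=[L,F]\le R$. The group $R/R'$ is central in $L/R'$, with free quotient $L/R\cong\Theta$. This extension splits, so we have an exact sequence of $\Z Q$-modules
$$0\to R/R'\to(L/R')^{\rm ab}\to\Theta^{\rm ab}\to0.$$
The middle term is finitely generated. The relation module $\Theta^{\rm ab}$ is finitely presented, since $Q$ is of type ${\rm FP}_3$. So $R/R'$ is a finitely generated module, and $B$ exists.

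Now add to $F$ a generator $\zeta$ that maps to $1\in N$ and is fixed by $\Gamma$. For each $b\in B$, add to $\Gamma$ a free generator that maps to $1\in G$, sends $\zeta$ to $\zeta b$, and fixes the old generators of $F$. We keep the names $F,R,\Gamma,\Theta$ for the enlarged groups. The conjugate of the new generator by an element $\gamma$ of the old $\Gamma$ lies in $\Theta$ and sends $\zeta$ to $\zeta\gamma(b)$. Hence
\begin{equation}\label{orbit}
R\text{ is the normal closure in $F$ of the orbit }\Theta\cdot\zeta.
\end{equation}

In the rest of the proof, $R_0$ and $R_1$ denote normal closures in $F$ of finite subsets of $R$. Let $\Theta(R_0)$ consist of the elements of $\Theta$ that preserve $R_0$ and induce an inner automorphism of $F/R_0$. This group increases with $R_0$, and $\gamma\Theta(R_0)\gamma^{-1}=\Theta(\gamma R_0)$. The union of these groups is $\Theta$: each element of $\Theta$ differs by an inner automorphism of $F$ from an automorphism $w$ inducing the identity on $N$, and we can take $R_0$ to be normally generated by the $x^{-1}w^{\pm1}(x)$, with $x$ in a basis of $F$. Lifts to $\Gamma$ of $2$-tame elements are tame for this family, so Proposition \ref{central} applies.

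Let $S_1$ be a finite symmetric generating set of $\Gamma_1$. Choose $R_1\ni\zeta$ such that $c^{-1}scs^{-1}\in\Theta(R_1)$ for all $c\in C$ and $s\in S_1$. By (\ref{orbit}), there is a finite $C_0\subseteq C$ such that the normal closure of $\<C_0\>\cdot\zeta$ contains $s^{-1}R_1$ for all $s\in S_1$. Call $R_0$ \emph{good} if $\zeta\in R_0$ and $C_0\subseteq\Theta(R_0)$. Good subgroups exist, as $C_0$ is finite.

Let $R_0$ be good and $s\in S_1$. Then $R_0$ contains $\<C_0\>\cdot\zeta$, so $sR_0\ge R_1$. Hence $\zeta\in sR_0$, and for $c\in C_0$ we have $c\in scs^{-1}\Theta(R_1)\subseteq\Theta(sR_0)$. Thus $sR_0$ is good. By induction $\gamma R_0$ is good, and so contains $\zeta$, for every $\gamma\in\Gamma_1$. Since $\Theta\le\Gamma_1$, (\ref{orbit}) gives $R_0=R$. \qed

\section{The structure of arc stabilisers}

We prove the three statements of Theorem \ref{D} together. For part (1), put $k=1$ and let $\sigma$ be $\{\alpha\}$ or $\{\alpha,\beta\}$. For part (2), put $k=2$ and $\sigma=\{\alpha\}$. In each case at least $2k+4$ marked points do not lie on $\sigma$; we call these points \emph{free}.

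Put $a=[\alpha]$, $\bar H=a^\perp/\Z a$, $\bar G=G_\sigma/\<z\>$ and $\bar N=N(S/\alpha)_{\sigma\smallsetminus\alpha}$. The kernel $\Pi$ of $p_\alpha$ on $\bar G$ is the group of even loops, which is free of finite rank. By Lemma \ref{section}, the kernel of the action of $\bar G$ on $\bar H$ is
$$\G=\Pi\rtimes\bar N.$$
For $b\in a^\perp$, define a character $\chi_b$ of $\G$ by $\gamma b=b+\chi_b(\gamma)a$, and extend this definition linearly to $b\in\bar H\otimes\R$. The common kernel of these characters is $N_\sigma$. By (\ref{push}), $\chi_b$ is non-zero on $\Pi$ unless $b$ lies in the span of the classes of $\sigma$, in which case $\chi_b=0$. Let $\mathbb S$ be the sphere of non-zero characters $\chi_b$ modulo positive scalars.

An \emph{approximation} $P$ to $\bar N$ is a finitely generated subgroup if $k=1$, and a finitely presented group with a surjection onto $\bar N$ if $k=2$. In the second case approximations exist by Proposition \ref{fg}. They are directed, by inclusion or by surjections over $\bar N$. Put $\G_P=\G\times_{\bar N}P=\Pi\rtimes P$. By Section \ref{sigma}, Theorem \ref{D} will follow if we show that
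\begin{equation}\label{goal}
\mathbb S\subseteq\Sigma^k(\G_P)\quad\text{for all sufficiently large }P.
\end{equation}

\subsection{Raising cells}
Fix $\chi\in\mathbb S$ and a subgroup $\G^+$, with $\G\le\G^+\le\bar G$, to which $\chi$ has been extended. Let $\A$ consist of a basis of $\Pi$ and its inverses. For $\gamma\in\G^+$, let $d(\gamma)$ be the largest value of $|\chi|$ on a prefix of one of the reduced words for $\gamma^{\pm1}u\gamma^{\mp1}$ with $u\in\A$. Put $\delta(\gamma)=d(\gamma)+|\chi(\gamma)|$. This function is symmetric, and substituting words shows that it is subadditive.

Let $Y$ be a Cayley complex for $\G_P$ as in Section \ref{sigma}, chosen as follows. If $k=1$, the generating set contains $\A$, and we call the $\A$-edges \emph{basic}. If $k=2$, the generating set is $\A\cup X$, where $X$ generates $P$. The relations include those that express each $x^{\pm1}ux^{\mp1}$ as a word in $\A$, and we call their $2$-cells \emph{basic}. A $k$-cell has \emph{width at most $r$} if it has a translate with $1$ as a vertex and $\delta\le r$ on all its vertices.

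\begin{lemma}\label{raise}
There is a constant $C_0$, depending only on $\chi$ and the basic cells, with the following property. Let $Y_0\subseteq Y$ be an invariant subcomplex containing the $(k-1)$-skeleton and the basic cells, and suppose that all cells outside $Y_0$ have width at most $r$. If an equivariant cellular map $\phi:Y_0\to Y$ raises the height of every cell by more than $r+C_0$, then $\chi\in\Sigma^k(\G_P)$.
\end{lemma}

\begin{proof}
Choose $u\in\A$ with $\chi(u)>0$. In each orbit of cells outside $Y_0$ choose a cell $e$ with $\delta\le r$ on its vertices, and let $h$ be its height. Join each vertex $y$ of $e$ to $uy$ by the path that spells the reduced word for $y^{-1}uy$. These paths have height at least $h-r$. If $k=2$, the loop formed by two consecutive paths and the corresponding edges of $e$ and $ue$ either lies in a tree of $\A$-edges, or is carried into such a tree by one row of basic cells. Thus $\partial e$ is homotopic to $u\partial e$ in $Y_0$, at height at least $h-r-C_0$. The same then holds for $u^j\partial e$, for all $j>0$.

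It follows that $\phi(\partial e)$ is homotopic to $u^j\phi(\partial e)$ at height greater than $h$. As $Y$ is $(k-1)$-connected, $\phi(\partial e)$ bounds a $k$-disc. For large $j$, the translate of this disc by $u^j$ has height greater than $h$. So $\phi$ extends equivariantly over the orbit of $e$, raising heights.
\end{proof}

Applying the lemma to a large power of a given height-raising map, we obtain:
\begin{equation}\label{mono}
\text{if $\chi\in\Sigma^k(\G_P)$, then $\chi\in\Sigma^k(\G_{P'})$ for every larger approximation $P'$.}
\end{equation}

\subsection{Commuting multitwists}
If $k=1$, let $L$ be a rose with fundamental group $\Pi$. If $k=2$, fix a finite generating set $X$ of $\bar N$, and let $L$ be the presentation complex of $\Pi\rtimes F(X)$ given by the basic relations. In both cases $\pi_1L$ maps to $\G$.

For a class $b\in a^\perp$, let $\G^+<\bar G$ be the stabiliser of its image in $\bar H$. The formula $\gamma b=b+\chi(\gamma)a$ extends $\chi=\chi_b$ to $\G^+$.

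\begin{lemma}\label{twists}
There are an arc $\eta$ disjoint from $\sigma$, with class $b$, a triangulation of $L$, and an integer $m>0$, for which the following holds. One can assign elements $c_v\in\G^+$ to the vertices $v$ of the triangulated universal cover $\tilde L$, equivariantly for conjugation, so that $\chi(c_v)=m$ and adjacent vertices are assigned commuting elements.
\end{lemma}

\begin{proof}
Let $\Delta$ be the disc complementary to $\alpha$. A \emph{block system} is an isotopy class of families of at least two disjoint discs in $\Delta$, each containing a positive even number of free points, which together contain all the free points and the arc $\beta$ if it is present. Order block systems by inclusion. We first construct an equivariant map from $\tilde L$ to the order complex of this poset.

Shrink $\beta$ to a point, arrange the points of $\Delta$ in a row, and consider the braid group of all these points, with its Artin presentation. Each braid $w$ gives a family of \emph{cuts}, the images under $w$ of the vertical arcs between consecutive points. Multiplying $w$ on the right by an Artin generator changes only one cut. Call a cut \emph{even} if it has a positive even number of free points on each side. At least $k+1$ different numbers occur on the left of even cuts. Any non-empty set of even cuts of $w$, with different numbers on the left, defines a block system.

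If $k=1$, the block systems obtained from one braid form a connected poset, and adjacent braids have a block system in common. So the poset of block systems is connected, and the equivariant map exists.

If $k=2$, a cell of the Cayley $2$-complex of the braid group involves at most two generators. So at least one even cut is left unchanged by them. Assign to the cell the block system defined by all such cuts. This is an equivariant map of posets. The Cayley complex is simply connected, and $\pi_1L$ acts on it, because the centre of a pure braid group is a direct factor. So $\tilde L$ maps equivariantly to the Cayley complex, and hence to the poset of block systems.

Triangulate $L$ so that the map is simplicial. For a block system, the region of $\Delta$ outside the blocks lifts homeomorphically to $\tilde S$. So the boundaries of the blocks have lifts with classes $y_i$ satisfying $\sum y_i=a$. Let $I$ be the span of the classes of $\sigma$. Each $y_i$ is non-zero in $I^\perp/I$. As $\G$ acts trivially there, only finitely many classes in $I^\perp/I$ arise from the vertices of $\tilde L$. By Lemma \ref{image}, $G_\sigma$ has Zariski dense image in $\Sp(I^\perp/I)$. So there is an arc $\eta$, disjoint from $\sigma$, whose class $b$ has $\<b,y_i\>\ne0$ for all these classes.

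Let $m$ be a positive common multiple of the numbers $2\<b,y_i\>$. Let $c_v$ be the product of the twists about the blocks at $v$, with exponents $m/(2\<b,y_i\>)$. Then $c_vb=b+m\sum y_i=b+ma$. Comparable block systems have disjoint boundaries, so their multitwists commute.
\end{proof}

We fix these choices of $\eta$, $b$, $\chi$ and $\G^+$. The elements $c_v$ need not lie in $\G$, and we must measure the cost of correcting them. If $k=1$, put $\ell=\delta$. If $k=2$, for $y\in\G$ let $\omega(y)$ be the least $r$ such that $y$ is represented by a word in $\A\cup X^{\pm1}$ with $\delta\le r$ on all prefixes. Then $\omega$ is subadditive, and
$$\omega(\gamma y\gamma^{-1})\le\omega(y)+2\delta(\gamma)+\max_{s\in\A\cup X^{\pm1}}\omega(\gamma s\gamma^{-1})\qquad(\gamma\in\G^+).$$
So we may define
$$\ell(\gamma)=\max\Big\{\delta(\gamma),\ \sup_{y\in\G}|\omega(\gamma y\gamma^{-1})-\omega(y)|\Big\}.$$
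In both cases $\ell$ is finite, symmetric and subadditive on $\G^+$.

\begin{lemma}\label{cheap}
For each $c=c_v$ and $\epsilon>0$, there are $j>0$ and $\gamma\in c^j\G$ with $\ell(\gamma)\le\epsilon j$.
\end{lemma}

\begin{proof}
Let $k=1$, and let $\Lambda$ be the image of $G_{\sigma\cup\eta}$ in $\G^+$. For some $j>0$ and $u\in\Pi$, the element $c^ju$ fixes $b$. By Lemma \ref{image}, some positive power of $c$ therefore lies in $\Lambda\G$. So it is enough to show that $\delta$ is bounded on $\Lambda$. We have $\chi(\Lambda)=0$. Regard $\Pi$ as the fundamental group of a punctured double cover. An element of $\Lambda$ does not change the number of times a loop crosses the preimage of $\eta$. So it sends each $u\in\A$ to a product of boundedly many factors, each from a fixed finite set or from the fundamental group of the complement of that curve. The latter group is finitely generated and is killed by $\chi$, by (\ref{push}). Hence $d$ is bounded on $\Lambda$.

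Let $k=2$. By Lemma \ref{image}, $\G^+/\G$ has finite index in the stabiliser of $b$ in $\Sp(\bar H)$. Give it the length function obtained by minimising $\ell$ over cosets. We must show that $c$ has stable length zero. The $y_i$ span an isotropic subspace $J$, and $c$ corresponds to a tensor in ${\rm Sym}^2J$ that annihilates $b$. This tensor lies in ${\rm Sym}^2(J\cap b^\perp)$. So a power of $c$ acts as a product of commuting powers of transvections $T_y$ with $y\in b^\perp$. As $\bar H$ has rank at least $6$, there are $v,w$ orthogonal to $y$ and $b$ with $\<v,w\>\ne0$. The elements $E_{y,v}$ and $E_{y,w}$ fix $b$, and
$$[E_{y,v}^i,E_{y,w}^i]=T_y^{\pm2i^2\<v,w\>}.$$
So each of these powers of transvections has stable length zero, and hence so does $c$.
\end{proof}

\begin{proposition}\label{one}
For some approximation $P$, we have $\chi\in\Sigma^k(\G_P)$.
\end{proposition}

\begin{proof}
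Put $\epsilon=1/40$. By Lemma \ref{cheap}, after replacing all the $c_v$ by a common power and changing $m$ accordingly, there are $\gamma_v\in c_v\G$ with $\ell(\gamma_v)\le\epsilon m$. We take $\gamma_v$ to depend only on the image of $v$ in $L$, and we order the vertices of the triangulation of $L$. Choose, equivariantly, a vertex of each original cell of $\tilde L$. For a point $y$ in the interior of that cell, let $f(y)\in\G$ be the image of the chosen vertex.

Let $n$ be large. Below, $O(1)$ denotes a quantity bounded independently of $n$. For $p=(y,s)\in\tilde L\times[0,n]$, where $y$ has barycentric coordinates $(y_v)$, put
$$c(p)=\prod_vc_v^{\lfloor sy_v\rfloor},\qquad\gamma(p)=\prod_v\gamma_v^{\lfloor sy_v\rfloor},\qquad\Psi(p)=c(p)f(y)\gamma(p)^{-1}.$$
The function $\Psi$ is equivariant and takes values in $\G$. We have $\Psi(y,0)=f(y)$ and
\begin{equation}\label{gain}
\chi(\Psi(y,n))\ge\chi(f(y))+(1-\epsilon)mn-O(1).
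\end{equation}

Subdivide the product cell structure on $L\times[0,n]$ into simplices so small that each function $sy_v$ varies by less than $1$ on each of them. Label an edge $pp'$ by $h=\Psi(p)^{-1}\Psi(p')$. Since the $c_v$ on a simplex commute,
$$h=\gamma(p)\,\xi\,\gamma(p')^{-1},$$
where $\xi$ lies in a finite set independent of $n$. In particular, $\delta(h)\le2\epsilon mn+O(1)$.

Suppose that $k=1$. Let $\G_P$ be generated by $\A$ and the finitely many labels, and let $Y_0$ be the union of the basic edges. The labelled edges of $L\times\{n\}$ define an equivariant map $Y_0\to Y$, which by (\ref{gain}) raises heights by at least $(1-\epsilon)mn-O(1)$. For large $n$, Lemma \ref{raise} applies.

Suppose that $k=2$. We claim that $\omega(h)\le7\epsilon mn+O(1)$. Let $W_0$ be a product of at most $n$ letters $\gamma_v$, with the $v$ in one simplex. Let $W_1,\dots,W_r$ be obtained from it by successively interchanging adjacent letters. Then $W_iW_{i+1}^{-1}$ is the conjugate, by a prefix of $W_i$, of one of finitely many commutators, and these commutators lie in $\G$. Hence
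$$\omega(W_0W_r^{-1})\le\max_i\big(\delta(W_0W_i^{-1})+\omega(W_iW_{i+1}^{-1})\big)\le3\epsilon mn+O(1).$$
Now rearrange $\gamma(p)$ as $UV$ and $\gamma(p')$ as $UV'$, where $V$ and $V'$ have at most three letters. The claim follows from
$$h=\gamma(p)(UV)^{-1}\cdot U(V\xi V'^{-1})U^{-1}\cdot(UV')\gamma(p')^{-1}.$$

Represent each label by a word that satisfies this bound. On the original $1$-skeleton of $L\times\{0\}$ use the obvious words, of length at most one. Each triangle now spells a word that is trivial in $\G$ and has width at most $21\epsilon mn+O(1)$. The kernel of $\pi_1L\to\G$ is the kernel of $F(X)\to\bar N$. So by adding these words as relators, we obtain a presentation of a group $\G_P$.

The labelling maps the $2$-skeleton of $L\times[0,n]$ to the new presentation complex, inducing the natural map $\pi_1L\to\G_P$. Its restriction to $L\times\{n\}$ therefore gives an equivariant cellular map $Y_0\to Y$, where $Y_0$ consists of the $1$-skeleton and the basic cells. By (\ref{gain}) and the claim, this map raises heights by at least $(1-8\epsilon)mn-O(1)$. As $1-8\epsilon>21\epsilon$, Lemma \ref{raise} applies for large $n$.
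\end{proof}

\subsection{Proof of Theorem \ref{D}}
Let $\mathcal O\subseteq\mathbb S$ be the union of the open sets $\mathbb S\cap\Sigma^k(\G_P)$. It is invariant under conjugation by $\bar G$, which permutes the approximations. By Proposition \ref{one} it contains $\chi_b$.

Let $\chi_{b'}\in\mathbb S$. Choose an integral class $y$, orthogonal to the classes of $\sigma$, with $\<b',y\>\ne0$ and $\<y,b\>\ne0$. By Lemma \ref{image}, powers of $T_y$ and $T_b$ are induced by $\bar G$. Applying large powers of $T_y$, of the appropriate sign, we see that the closure of the orbit of $\chi_{b'}$ contains $\chi_y$. Applying powers of $T_b$, we see that it contains $\chi_b$. As $\mathcal O$ is open and invariant, $\chi_{b'}\in\mathcal O$.

Thus $\mathcal O=\mathbb S$. Compactness of $\mathbb S$ and (\ref{mono}) give (\ref{goal}). \qed

\section{Lifting to finitely presented covers}

Throughout this section $g\ge4$. By Proposition \ref{fg}, $N$ is the direct limit of a sequence of surjections $P_1\to P_2\to\cdots$ of finitely presented groups. A \emph{lift} of a subgroup $A\le N$ is a homomorphism $A\to P_j$ that covers the inclusion. We identify two maps if they become equal in some later $P_j$. Identities between lifts are meant in this sense: they hold in a single $P_j$ for all values of the variables. Two lifts agree on any finitely generated subgroup. If they agree on finitely many subgroups, they agree on the group that these generate.

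More generally, write a countable group $A$ as a direct limit of a sequence of finitely presented groups $A_j$. For a fixed set $I$, put $\widehat A=\varinjlim A_j^I$. A homomorphism from a finitely presented group to $A$ factors through some $A_j$, and any two factorisations eventually agree. So $\widehat A$ is independent of the sequence and is functorial in $A$. An element of $A^I$ whose coordinates lie in a finitely generated subgroup has a preimage in $\widehat A$.

By Theorem \ref{D}(2), $N_\alpha$ is a direct limit of finitely presented groups $E_\alpha=N_\alpha\times_{N(S/\alpha)}P$. Each of these contains $K_\alpha$ as a normal subgroup. Factoring $E_\alpha\to N$ through some $P_j$ and restricting, we obtain a lift $s_\alpha$ of $K_\alpha$. It is independent of all choices. In particular, conjugation by $\gamma\in G$ carries $s_\alpha$ to $s_{\gamma\alpha}$.

\begin{lemma}\label{pair}
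Let $\alpha$ and $\beta$ be disjoint arcs. Then
\begin{enumerate}
\item $s_\alpha(u)s_\beta(v)s_\alpha(u)^{-1}=s_\beta(uvu^{-1})$ for $u\in K_\alpha\cap N_\beta$ and $v\in K_\beta$;
\item $s_\alpha=s_\beta$ on $K_\alpha\cap K_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=N_\alpha\cap N_\beta$, and consider the retractions $e_\alpha=j_\alpha p_\alpha$ and $e_\beta=j_\beta p_\beta$ of $A$ given by Lemma \ref{section}. Suppose that $w\in\widehat A$ lies over $\kappa\in A^I$ and that $\widehat p_\alpha(w)=1$. Then the image of $w$ in $\widehat N_\alpha=\varinjlim E_\alpha^I$ is $\kappa\in K_\alpha^I$, so its image in $\widehat N$ is $s_\alpha\circ\kappa$.

For (1), let $I=K_\alpha\cap N_\beta$ and let $\kappa$ be the inclusion. By Theorem \ref{D}(1), $\kappa$ has a preimage $w\in\widehat A$. The element $w_1=w\,\widehat e_\alpha(w)^{-1}$ also lies over $\kappa$, and it is killed by $\widehat p_\alpha$. So the map $s_\alpha\circ\kappa$ factors through $\widehat A$, and hence through some $E_\beta$. The required identity holds in $E_\beta$.

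For (2), let $I=K_\alpha\cap K_\beta$, and construct $w_1$ in the same way. Then $w_2=w_1\widehat e_\beta(w_1)^{-1}$ lies over $\kappa$ and is killed by $\widehat p_\beta$. It is also killed by $\widehat p_\alpha$, because $p_\alpha e_\beta$ factors through $p_\alpha$. So its image in $\widehat N$ equals both $s_\alpha\circ\kappa$ and $s_\beta\circ\kappa$.
\end{proof}

\begin{lemma}\label{system}
If $\sigma$ is a set of $g-1$ disjoint arcs, then $N_\sigma$ has a unique lift $s_\sigma$ that agrees with $s_\alpha$ on $J_\alpha=K_\alpha\cap N_\sigma$ for each $\alpha\in\sigma$.
\end{lemma}

\begin{proof}
By Lemma \ref{gen}(1), $N_\sigma$ is the product of the normal subgroups $J_\alpha$. This gives uniqueness. Suppose that a suitable lift $s$ has been defined on $J_\tau$, and let $\gamma\in\sigma\smallsetminus\tau$. By Lemma \ref{pair}(1), $s_\gamma$ and $s$ define a homomorphism on $J_\gamma\rtimes J_\tau$. By Lemmas \ref{gen}(2) and \ref{pair}(2), they agree on $J_\gamma\cap J_\tau$. So this homomorphism descends to $J_\gamma J_\tau$.
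\end{proof}

The \emph{defect} of a disc system is half the number of its odd discs, trivial discs included. A maximal set of disjoint arcs inside a system of defect $i$ has $g+1-i$ elements.

\begin{proposition}\label{canon}
Let $\D$ have defect at most $1$. Then the restriction $s_\D$ of $s_\sigma$ to $N_\D$ is the same for all sets $\sigma$ of $g-1$ disjoint arcs inside $\D$.
\end{proposition}

\begin{proof}
First consider $\sigma=\tau\cup\{\gamma\}$ and $\sigma'=\tau\cup\{\gamma'\}$, where $|\tau|=g-2$, in two situations.

(a) The arcs $\gamma$ and $\gamma'$ are disjoint. By Lemma \ref{gen}, $N_{\sigma\cup\sigma'}$ is generated by its subgroups $J_\alpha$ $(\alpha\in\tau)$, its subgroups $J_{\gamma'}\cap J_\alpha$ $(\alpha\in\sigma)$, and one further element. The lifts $s_\sigma$ and $s_{\sigma'}$ agree on each of these, by Lemma \ref{pair}(2). So they agree on $N_{\sigma\cup\sigma'}$.

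(b) The arcs $\gamma$ and $\gamma'$ lie in a disc $E$ that has three marked points and is disjoint from $\tau$. By Lemma \ref{gen}(1), $N_{\tau\cup E}$ is generated by its subgroups $J_\alpha$ $(\alpha\in\tau)$ and one further element. So the lifts agree on $N_{\tau\cup E}$.

Every $\sigma$ extends to a maximal set $\mu$ of disjoint arcs inside $\D$, and $|\mu|\ge g$. By (a), all subsets of $\mu$ of size $g-1$ give the same lift of $N_\D$. The product of the braid groups of the discs acts transitively on the sets $\mu$. It is generated by the half-twists about the arcs of chains, one in each disc, that contain $\mu$. Such a half-twist $h$ moves at most two arcs of $\mu$. If it moves $\gamma$, choose a set $\tau$ of $g-2$ arcs of $\mu$ that it does not move, and apply (b) with $\gamma'=h\gamma$. This shows that $\mu$ and $h\mu$ give the same lift, and the proposition follows.
\end{proof}

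\section{Tameness of transvections}

Let $g\ge3$ and fix a primitive class $x\in H$. We shall use the \emph{complex of symmetric cycles} $\mathcal B$ of Brendle, Childers and Margalit \cite[Section 2]{BCM}. It is a contractible polyhedral complex \cite[Theorem 2.1]{BCM} on which the stabiliser of $x$ in $G$ acts. Each cell $M$ determines a non-empty family of disjoint even curves in $S$, also denoted $M$, whose preimage supports a cycle representing $x$. Faces correspond to subfamilies.

Every non-zero class modulo $2$ is represented by a lift of an even curve, and the level $2$ group is transitive on the primitive vectors with a given reduction. So some even curve has a lift with class $x$. It gives a vertex $M_0$ of $\mathcal B$.

\subsection{Posets of disc systems}
Let $\mathcal P(M)$ be the poset of disc systems in the complement of $M$, ordered by inclusion. If $\D\le\D'$, then $G_{\D'}\le G_\D$. The class $x$ is orthogonal to $V_\D$ for each $\D\in\mathcal P(M)$. So by Lemma \ref{image} there is an even integer $m>0$ such that $T=T_x^m$ has a lift to $G_\D$, for all $M$ and all $\D\in\mathcal P(M)$. These lifts will be our local representatives of $T$. Let $t$ be the power of the twist about $M_0$ that lifts $T$, and let $\D_0$ consist of the two sides of $M_0$, so that $t\in G_{\D_0}$.

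The \emph{corank} of $\D\in\mathcal P(M)$ is the number of its discs, trivial ones included, minus the number of complementary regions of $M$ that contain marked points. Each region contains an even number of marked points, so the defect of $\D$ is at most its corank.

\begin{lemma}\label{conn}
An upward closed subset of $\mathcal P(M)$ that contains all elements of corank at most $j$ is $(j-1)$-connected.
\end{lemma}

\begin{proof}
Let $Z$ be a compact connected planar surface with non-empty boundary and $r\ge1$ marked points. Let $\mathcal C_r$ be the complex of curves that bound discs in $Z$ containing at least two marked points. We claim that $\mathcal C_r$ is $(r-3)$-connected. This is clear if $r\le2$. It is also clear if $Z$ is a disc, since the boundary is then a cone point.

Otherwise we use Harer's inductive argument \cite{Harer}. Forget a marked point $q$. The map to $\mathcal C_{r-1}$ is defined on the subcomplex spanned by all vertices except the discs that contain $q$ and exactly one other point. Its fibres are trees and it is a homotopy equivalence \cite[Section 7]{KLS}. The excluded vertices are pairwise non-adjacent, and the link of each maps isomorphically to $\mathcal C_{r-1}$. So $\mathcal C_r$ is homotopy equivalent to a wedge of suspensions of $\mathcal C_{r-1}$, and the claim follows.

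Sending a simplex to its set of maximal discs gives a homotopy equivalence from $\mathcal C_r$ to the poset of non-empty families of disjoint non-trivial discs in $Z$, because the fibre below each family is a cone. Now let $\D\in\mathcal P(M)$ have $r_i$ discs in the $i$th marked region, and shrink these discs to points. We see that $\mathcal P(M)_{>\D}$ is homotopy equivalent to the join of the complexes $\mathcal C_{r_i}$. It is therefore $(c-2)$-connected, where $c=\sum(r_i-1)$ is the corank of $\D$.

Starting from the given subset, add the remaining elements in order of increasing corank. Each step attaches a cone on a $(j-1)$-connected space. The result is $\mathcal P(M)$, which has a least element and so is contractible.
\end{proof}

Let $\mathcal Y(M)\subseteq\mathcal P(M)$ consist of the systems of defect at most $1$. It is connected, by Lemma \ref{conn}. Let $\mathcal T$ be the set of triples $(M,\D,\tau)$, where $\D\in\mathcal Y(M)$ and $\tau\in G_\D$ lifts $T$. Call two triples \emph{adjacent} if they have the same cell and comparable or equal systems, or if they have incident cells and the same pair $(\D,\tau)$. Since $\mathcal B$ and each $\mathcal Y(M)$ are connected, $\mathcal T$ is a connected graph. The stabiliser of $x$ in $G$ acts on it, by conjugation on the last entry, and $t$ fixes $\xi_0=(M_0,\D_0,t)$.

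\begin{proposition}\label{fg}
If $g\ge3$, then $\SI_g$ is finitely generated.
\end{proposition}

\begin{proof}
Let $y\in N$, and join $\xi_0$ to $y\xi_0$ in $\mathcal T$. This gives lifts $t=\tau_0,\dots,\tau_r=yty^{-1}$ of $T$ such that $\tau_i$ and $\tau_{i+1}$ lie in $G_{\sigma_i}$, for some set $\sigma_i$ of $g-1$ disjoint arcs. For all $n$,
$$t^nyt^{-n}y^{-1}=\prod_i\tau_i^n\tau_{i+1}^{-n}\in\prod_iN_{\sigma_i}.$$
By Lemma \ref{gen}(1) and Theorem \ref{D}(1), each $N_{\sigma_i}$ lies in a finitely generated subgroup of $N$. So $t$ is $1$-tame. As $x$ was arbitrary, Theorem \ref{C}(1) applies.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
The groups $\SI_2$ and $\SI_3$ are not finitely presented \cite{MM,BCM}. For $g\ge4$, Theorem \ref{C}(2) and Proposition \ref{fg} reduce the theorem to the following statement.

\begin{proposition}
If $g\ge4$, then $t$ is $2$-tame.
\end{proposition}

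\begin{proof}
Let $N=F/R$ and $f\in{\rm Aut}(F)$ be as in the definition, and take the groups $P_j$ of Section 4 to be quotients of $F$. Put $\widehat N=\varinjlim P_j^\Z$. This group contains $N$ as the constant sequences. It carries an action $w\mapsto{}^\gamma w$ of $G$, in which $N$ acts by conjugation, and a shift automorphism given by $(\mathsf Sw)_n=w_{n+1}$.

Let $\D$ have defect at most $1$, and let $\tau,\tau'\in G_\D$ be lifts of $T$. Using Proposition \ref{canon}, define
$$e_\D(\tau,\tau')=\big(s_\D(\tau^n\tau'^{-n})\big)_{n\in\Z}\in\widehat N.$$
Then $e_\D(\tau,\tau')e_\D(\tau',\tau'')=e_\D(\tau,\tau'')$, and $e_\D$ restricts to $e_{\D'}$ when $\D\le\D'$. The lifts $s_\D$ are natural under conjugation, so these functions are equivariant for the stabiliser of $x$. Since $\tau^{n+1}\tau'^{-n-1}=\tau(\tau^n\tau'^{-n})\tau^{-1}\cdot\tau\tau'^{-1}$, we also have
\begin{equation}\label{shift}
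\mathsf Se_\D(\tau,\tau')={}^\tau e_\D(\tau,\tau')\cdot\tau\tau'^{-1}.
\end{equation}

For a cell $M$, let $\mathcal U(M)$ be the set of functions $u$, from the pairs $(\D,\tau)$ with $(M,\D,\tau)\in\mathcal T$ to $\widehat N$, such that
$$u(\D,\tau)^{-1}u(\D',\tau')=e_\D(\tau,\tau')\quad\text{whenever }\D\le\D'.$$
We claim that $\mathcal U(M)$ is non-empty. Enlarge $\mathcal Y(M)$ by adding the systems of corank $2$ and defect $2$. The enlarged poset is simply connected, by Lemma \ref{conn}, and the new elements are minimal in it. For each new element $\D$, choose a set $\sigma$ of $g-1$ disjoint arcs inside $\D$, and define $e_\D$ using $s_\sigma$. By Proposition \ref{canon}, $e_\D$ still restricts to $e_{\D'}$ when $\D<\D'$. Choose one lift $\tau_\D\in G_\D$ of $T$ for each $\D$. The elements $e_\D(\tau_\D,\tau_{\D'})$ form a $1$-cocycle on a simply connected poset, so they have the form $u_\D^{-1}u_{\D'}$. The function $u(\D,\tau)=u_\D e_\D(\tau_\D,\tau)$ lies in $\mathcal U(M)$.

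Since $\mathcal Y(M)$ is connected, $\widehat N$ acts simply transitively on $\mathcal U(M)$ by left multiplication. If $M'$ is a face of $M$, restriction is therefore a bijection $\mathcal U(M')\to\mathcal U(M)$. Thus $\mathcal U$ is a local system on the contractible complex $\mathcal B$. It has a global section $u:\mathcal T\to\widehat N$, unique up to left multiplication.

Put $e(\xi,\xi')=u(\xi)^{-1}u(\xi')$ for $\xi,\xi'\in\mathcal T$. By the uniqueness of $u$, this function is equivariant for the stabiliser of $x$. It satisfies (\ref{shift}) for adjacent triples, with $\tau,\tau'$ their last entries. That identity is preserved under composition, so it holds for all pairs of triples.

Now define
$$\theta:N\to\widehat N,\qquad\theta(y)=e(\xi_0,y\xi_0)\,y.$$
By equivariance, $\theta$ is a homomorphism. Its coordinate at $0$ is the identity map of $N$. Using (\ref{shift}) and $t\xi_0=\xi_0$, we get
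$$\mathsf S\theta(y)={}^te(\xi_0,y\xi_0)\cdot t(yty^{-1})^{-1}y=e(\xi_0,tyt^{-1}\xi_0)\,tyt^{-1}=\theta(tyt^{-1}).$$

Let $r\in R$. As $F$ is free of finite rank, for large $j$ the composite $F\to N\to\widehat N$ is induced by a sequence of homomorphisms $\theta_n:F\to P_j$. By increasing $j$, we can impose any finite set of equations that hold in $\widehat N$. So we may assume that $\theta_0$ is the quotient map, and that $\theta_{n+1}=\theta_n\circ f$ and $\theta_n(r)=1$ for all $n\in\Z$. Then $\theta_0(f^n(r))=\theta_n(r)=1$ for all $n$. So the orbit of $r$ lies in the kernel of $F\to P_j$, which is the normal closure of a finite subset of $R$.
\end{proof}

\subsection{Proof of Corollary \ref{B}}
For odd $n$, the result follows from Theorem \ref{A} and the isomorphism $\BI_{2g+1}\cong\SI_g\times\Z$ of \cite[Theorem 4.2]{BM}.

Let $n=2g$. The group $\BI_{2g}$ is the kernel of the action of $B_{2g}$ on the homology of the double cover of the disc, relative to one point on each of its two boundary circles \cite[Section 1]{BMP}. Gluing these circles together identifies this homology group with $H$, and $\BI_{2g}$ with $N_\alpha<\SI_g$. If $g\ge5$, then by Theorem \ref{A} we may take $P=\SI_{g-1}$ in Theorem \ref{D}(2), so $N_\alpha$ is finitely presented. If $g$ is $3$ or $4$, then by Lemma \ref{section} $N_\alpha$ retracts onto $\SI_{g-1}$, which is not finitely presented. Finally, $\BI_4$ is free of infinite rank, by a theorem of Smythe (see \cite[Section 1]{BMP}). \qed

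\begin{remark}
By \cite{BCM}, $\SI_g$ is not of type ${\rm FP}_{g-1}$. Thus $\SI_4$ is finitely presented but not of type ${\rm FP}_3$. One may expect $\SI_g$ to be of type ${\rm F}_{g-2}$ in general; we have not proved this for $g\ge5$.
\end{remark}

\end{document}
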